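\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}[1]{\langle #1\rangle}

\begin{document}

\title[Spectral synthesis for symmetric sets]
{Wiener algebras and spectral synthesis for symmetric Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the symmetric Cantor set of all sums $\sum\eps_kt_k$, $\eps_k\in\{0,1\}$, where $t_k>\sum_{j>k}t_j$.
We prove that $E$ need not be a set of spectral synthesis for the Wiener algebra. Counterexamples exist with
$t_k-4^{-k}$ tending to zero as fast as desired, and they fail weak synthesis as well. Moreover, the classical
sufficient condition $\sum(t_{k+1}/t_k)^2<\infty$ is sharp: the inequalities $t_{k+1}/t_k\le\xi_k$ guarantee
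synthesis if and only if $\sum\xi_k^2<\infty$. Both directions rest on a quantitative passage from Fourier integrals to
Fourier series by piecewise linear interpolation.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the question whether every symmetric Cantor set on the line is a set of spectral synthesis.
We answer it in the negative and find exactly how thin such a set must be for its thinness to force synthesis.
Let us first fix the notation.

Put $e(x)=e^{2\pi ix}$, and let $\dd x$ be the distance from $x$ to $\Z$. We use the Wiener algebra
$$W=\biggl\{f:\ f(x)=\int_\R e(\lambda x)\,d\sigma(\lambda),\ \operatorname{var}\sigma<\infty\biggr\},
\qquad\|f\|=\operatorname{var}\sigma,$$
and its closed ideal $W_0$, which corresponds to absolutely continuous $\sigma$. The norm is invariant under translations
and dilations. For a periodic function, it is the sum of the moduli of the Fourier coefficients. For a finite measure $\mu$, we write
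$$\widehat\mu(\lambda)=\int_\R e(\lambda x)\,d\mu(x),\qquad\|\mu\|_*=\sup_\lambda|\widehat\mu(\lambda)|,$$
so that $|\int f\,d\mu|\le\|\mu\|_*\|f\|$ for $f\in W$.

Given a compact $E\subset\R$, let $I(E)$ consist of the $f\in W_0$ that vanish on $E$. Let $J(E)$ be the closure in $W_0$
of the set of functions that vanish in a neighborhood of $E$. One calls $E$ a \emph{set of synthesis} if $I(E)=J(E)$, and a
\emph{set of weak synthesis} \cite{Wa} if every $f\in I(E)$ has a power in $J(E)$.
A \emph{symmetric set} is a set of the form
\begin{equation}\label{sym}
E(t)=\biggl\{\sum_{k=1}^\infty\eps_kt_k:\ \eps_k\in\{0,1\}\biggr\},\qquad t_k>\sum_{j>k}t_j>0.
\end{equation}
Throughout, $\eps_k$ stands for $0$ or $1$. The simplest examples are the sets $E(\rho)$, where
\begin{equation}\label{rho}
\rho_0=1,\qquad\rho_k=\frac1{b_1\cdots b_k},\qquad b_k\ge4\ \text{ integers}.
\end{equation}
Note that $\sum_{j>k}\rho_j\le\rho_k/3$.

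The history of the question is briefly this. Synthesis fails for the sphere in $\R^3$ (Schwartz \cite{Sz}) and for certain compact
subsets of the line (Malliavin \cite{Ma}). The method of Varopoulos \cite{Va} finds such subsets inside every symmetric set.
For the symmetric sets themselves, the known results are positive. Herz \cite{He} proved synthesis for the ternary Cantor set,
and his method covers every $E(\rho)$. Meyer \cite{Me1} proved it for $t_k=\theta^{-k}$, where $\theta>2$ is a Pisot number.
Schneider \cite{Sc} proved it for the \emph{ultrathin} sets, that is, under the condition
\begin{equation}\label{thin}
\sum_{k=1}^\infty\Bigl(\frac{t_{k+1}}{t_k}\Bigr)^2<\infty;
\end{equation}
see also \cite{Me2}. Square summability was known to be the right condition in questions of uniqueness and of isomorphism of
restriction algebras \cite{Sa,Sc}. To our knowledge, however, it has remained open whether synthesis requires any condition
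on $t$ at all. The classical theory is presented in \cite{KS}, \cite{Me2} and \cite{GM}; for recent work on sets of synthesis,
see \cite{LuTu}.

Our main result, Theorem \ref{main}, says that if $\sum b_k^{-2}=\infty$, then an arbitrarily small perturbation of $\rho$
destroys even weak synthesis. This applies, for instance, to $\rho_k=4^{-k}$. Together with Schneider's theorem, it gives the following.

\medskip
{\bf Criterion.} {\it Let $\xi_k>0$. All symmetric sets with $t_{k+1}/t_k\le\xi_k$, $k\ge1$, are sets of synthesis if and
only if $\sum\xi_k^2<\infty$. The same holds for weak synthesis.}
\medskip

Liflyand and Trigub \cite{LT} pass between Fourier integrals and Fourier series by means
of the \emph{zigzag} $\ell_\phi$, the function that agrees with $\phi$ on $\Z$ and is linear between consecutive integers.
This passage costs nothing: $\ell_\phi\in W_0$ whenever $\phi\in W_0$, and
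\begin{equation}\label{zig}
\|\ell_\phi\|\le\|\phi\|.
\end{equation}
We use \eqref{zig} in Proposition \ref{herz}, and a similar interpolation in the frequency variable to replace an exponential on a short interval by a periodic function.
Since the interpolant has norm exactly one, only a second-order error has to be paid for. Thus the replacement can be made at
arbitrarily many scales at once. We combine this with Schwartz's idea of differentiating a measure across its support. Here
derivatives are replaced by a chain of difference quotients, each tied to the next by one of the generators $t_k$.

Section \ref{con} contains the interpolation estimate and the main theorem. In Section \ref{suf}, we give short proofs of
the two known positive results with which it is to be compared. The Criterion is completed in Section \ref{nec}, and some remarks
close the paper.

\section{Interpolation and the failure of synthesis}\label{con}

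Below, $C$ denotes absolute constants, which may differ from place to place.

\subsection{}
We start with the periodic substitute for an exponential.

\begin{theorem}\label{per}
There is an absolute constant $C_0$ with the following property. For all $v\in\R$ and $0<\xi\le\frac12$, there is a
$1$-periodic function $P_{v,\xi}\in W$ such that
$$P_{v,\xi}(y)=e(vy)\quad(0\le y\le\xi),\qquad\|P_{v,\xi}\|\le1+C_0\xi^2\dd v.$$
\end{theorem}

\begin{proof}
Multiplying by $e(jy)$, $j\in\Z$, and conjugating, we may assume that $0\le v\le\frac12$. The zigzag of $w\mapsto e(wy)$
takes at $w=v$ the value $1-v+ve(y)$. As a function of $y$, this is $1$-periodic and has norm $1$. The error
$$R(y)=e(vy)-(1-v+ve(y))$$
satisfies $R(0)=R'(0)=0$ and $|R''|\le Cv$. Fix a smooth $\chi$ equal to $1$ on $[0,1]$ and supported in $[-\frac13,\frac43]$,
and put $r(y)=\chi(y/\xi)R(y)$. Then $|r|\le Cv\xi^2$, $|r''|\le Cv$, and $r$ is supported in an interval of length $5\xi/3<1$
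containing $[0,\xi]$. Hence $\sum_{j\in\Z}r(y+j)$ equals $R(y)$ on $[0,\xi]$, and its $j$th Fourier coefficient is at most
$Cv\min(\xi^3,\xi j^{-2})$ in modulus. These bounds add up to at most $Cv\xi^2$, so we may take
$$P_{v,\xi}(y)=1-v+ve(y)+\sum_{j\in\Z}r(y+j).\qedhere$$
\end{proof}

Bounds of the form $1+O(\xi^2)$ are familiar from the theory of ultrathin sets \cite{Sc,Me2}. What we need in addition is the
factor $\dd v$.

\subsection{}
We now come to the main result.

\begin{theorem}\label{main}
Let $\rho$ be given by \eqref{rho}, with $\sum b_k^{-2}=\infty$, and let $\eta_k>0$ be arbitrary. There exist a symmetric set
$E=E(t)$ with
$$\rho_k\le t_k\le\rho_k+\eta_k,\qquad k\ge1,$$
and a function $f\in I(E)$ such that, for every $m\ge1$, the power $f^m$ lies outside the closure of $J(E)+f^{m+1}W_0$.
In particular, $E$ is neither a set of synthesis nor a set of weak synthesis.
\end{theorem}

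The sequence $t$ is built from finite blocks. They are supplied by the next lemma, whose proof follows that of the theorem.
Its first assertion makes the natural measure of a block smooth under a shift by $h$. The other two say that this shift is
nevertheless detected exactly by a function of moderate norm.

\begin{lemma}\label{block}
Under the assumptions of Theorem \ref{main}, there is a constant $C_1$, depending only on $(b_k)$, with the following property.
Given integers $p\ge0$, $n\ge1$ and a number $\gamma>0$, one can find integers $p<K\le q$ with $h:=\rho_K\le\gamma$, numbers
$$s_k\in\rho_q\Z\cap[\rho_k,\rho_k+\eta_k]\qquad(p<k\le q,\ k\ne K),$$
and a $\rho_p$-periodic function $u\in W$ such that

1) $\dd{\lambda h}^2\prod_k|\cos\pi\lambda s_k|\le4^{-n}$ for all $\lambda\in\R$;

2) $u\bigl(\sum_k\eps_ks_k+\kappa h+y\bigr)=\kappa$ for all $\eps_k$, all $\kappa\in\{0,1,2,3,4\}$ and $0\le y\le\rho_q/2$;

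3) $\|u\|\le C_1n2^n$.

\noindent The product and the sum are taken over $p<k\le q$, $k\ne K$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eta_k\le\rho_k/10$.

\emph{The set.} Arrange the pairs $(\nu,n)$, $1\le\nu\le n$, in the order
$$(1,1),\ (1,2),\ (2,2),\ (1,3),\ (2,3),\ (3,3),\ \dots$$
For each pair in turn, apply Lemma \ref{block} with this $n$, with $p$ equal to the preceding $q$ (initially $p=0$), and with
$\gamma=\frac1{50}\min(\rho_p,\eta_1,\dots,\eta_p)$. Denote the resulting $K,h,u$ by $K(\nu,n)$, $h_{\nu,n}$, $u_{\nu,n}$.
Call the positive integers other than the $K(\nu,n)$ \emph{ordinary}, and put
\begin{equation}\label{deft}
t_k=s_k\quad(k\text{ ordinary}),\qquad t_{K(\nu,n)}=h_{\nu,n}+3h_{\nu,n+1}.
\end{equation}
Since $(\nu,n+1)$ comes after $(\nu,n)$, we have $3h_{\nu,n+1}\le\eta_{K(\nu,n)}$. Thus $\rho_k\le t_k\le\rho_k+\eta_k$ for all $k$.
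Also $\sum_{j>k}t_j\le\frac{11}{30}\rho_k<t_k$, so $E=E(t)$ is a symmetric set.

\emph{The function.} Let $X$ be the set of all sums
\begin{equation}\label{X}
x=\sum_{k\text{ ordinary}}\eps_ks_k+\sum_{\nu\le n}\kappa_{\nu,n}h_{\nu,n},\qquad\kappa_{\nu,n}\in\{0,1,2,3,4\}.
\end{equation}
Consider the block $(p,q]$ of a pair $(\nu,n)$. The terms of \eqref{X} from earlier blocks belong to $\rho_p\Z$.
The numbers $h$ of later blocks are distinct terms of $\rho$ not exceeding $\rho_q/50$. Hence the later blocks contribute at most
\begin{equation}\label{tail}
\frac{11}{30}\rho_q+4\cdot\frac43\cdot\frac{\rho_q}{50}<\frac{\rho_q}2.
\end{equation}
By assertion 2) of the lemma, $u_{\nu,n}(x)=\kappa_{\nu,n}$. The same estimate with $q=0$ shows that $X\subset[0,\frac12]$.
Take $\chi\in W_0$ equal to $1$ on $[0,1]$, and put
\begin{equation}\label{deff}
f=\chi\sum_{\nu\le n}(-3)^{-n}u_{\nu,n}.
\end{equation}
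By 3), the series converges in norm, because $\sum n^2(2/3)^n<\infty$. So $f\in W_0$, and at the point \eqref{X}
\begin{equation}\label{fx}
f(x)=\sum_{\nu\le n}(-3)^{-n}\kappa_{\nu,n}.
\end{equation}
By \eqref{deft}, a point $\sum\eps_kt_k$ of $E$ has the form \eqref{X} with
$$\kappa_{\nu,\nu}=\eps_{K(\nu,\nu)},\qquad\kappa_{\nu,n}=\eps_{K(\nu,n)}+3\eps_{K(\nu,n-1)}\quad(n>\nu).$$
In \eqref{fx}, the digit $\eps_{K(\nu,n)}$ then has the coefficient $(-3)^{-n}+3(-3)^{-n-1}=0$. Therefore $f\in I(E)$.

\emph{The functionals.} Let $\mu_\nu$ be the convolution of the measures $\frac12(\delta_0+\delta_{s_k})$ over all ordinary $k$
in the blocks of the pairs $(\nu,n)$, $n\ge\nu$. By 1),
\begin{equation}\label{decay}
\dd{\lambda h_{\nu,n}}^2\,|\widehat{\mu_\nu}(\lambda)|\le4^{-n},\qquad\lambda\in\R,\ n\ge\nu.
\end{equation}
For $N\ge\nu$, define the measure
$$S_{\nu,N}=\mu_\nu*\biggl[(-3)^N(\delta_{h_{\nu,N}}-\delta_0)
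+\sum_{n=\nu}^{N-1}(-3)^n(\delta_{t_{K(\nu,n)}}-\delta_0)\biggr].$$
The transform of $S_{\nu,N+1}-S_{\nu,N}$ is
$(-3)^N\widehat{\mu_\nu}(\lambda)\,\Phi(\lambda h_{\nu,N},\lambda h_{\nu,N+1})$, where
$$\Phi(\alpha,\beta)=e(\alpha+3\beta)-e(\alpha)-3e(\beta)+3.$$
The function $\Phi$ is $1$-periodic in each variable and vanishes at the origin together with its gradient. Hence
$|\Phi(\alpha,\beta)|\le C(\dd\alpha^2+\dd\beta^2)$, and \eqref{decay} yields
\begin{equation}\label{cauchy}
\|S_{\nu,N+1}-S_{\nu,N}\|_*\le C(3/4)^N.
\end{equation}
In particular, $\sup_N\|S_{\nu,N}\|_*<\infty$ for each $\nu$.

Fix $m$, and put $T_N=S_{1,N}*\dots*S_{m,N}$ for $N\ge m$. The norms $\|T_N\|_*$ are bounded. Different $\nu$ use disjoint sets
of indices, so $T_N$ is supported within distance $h_{1,N}+\dots+h_{m,N}$ of $E$, and this distance tends to zero.
If $g$ vanishes near $E$, then $\int g\,dT_N=0$ for large $N$. By boundedness,
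\begin{equation}\label{J}
\lim_{N\to\infty}\int g\,dT_N=0,\qquad g\in J(E).
\end{equation}

\emph{The powers of $f$.} The measure $S_{\nu,N}$ has total mass zero. It is the sum of $(-3)^N\mu_\nu*\delta_{h_{\nu,N}}$,
on whose support $f=(-3)^{-N}$, and of a measure on $E$. Consequently,
\begin{equation}\label{fS}
f^lS_{\nu,N}=(-3)^{-N(l-1)}\mu_\nu*\delta_{h_{\nu,N}},\qquad l\ge1.
\end{equation}
If $x_\nu$ is in the support of $S_{\nu,N}$ for $1\le\nu\le m$, then $f(x_1+\dots+x_m)=f(x_1)+\dots+f(x_m)$ by \eqref{fx}. Hence
$$f^rT_N=\sum_{l_1+\dots+l_m=r}\frac{r!}{l_1!\cdots l_m!}\,(f^{l_1}S_{1,N})*\dots*(f^{l_m}S_{m,N}).$$
For $r=m$, every term with some $l_\nu=0$ has total mass zero, and the one remaining term gives
$$\int f^m\,dT_N=m!\,.$$
For $r=m+1$, every term has some $l_\nu\ge2$, so $\|f^{m+1}T_N\|_*=O(3^{-N})$ by \eqref{fS}. Thus \eqref{J} also holds for
$g\in f^{m+1}W_0$, and therefore on the closure of $J(E)+f^{m+1}W_0$. It fails for $g=f^m$, and the theorem follows.
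\end{proof}

\subsection{}
It remains to construct the blocks.

\begin{proof}[Proof of Lemma \ref{block}]
The series $\sum b_k^{-2}$ diverges over the even or over the odd indices. We can therefore choose disjoint finite sets
$D_0,\dots,D_n$ of integers greater than $p+1$, all these integers having the same parity, such that
$$16n\le\sum_{k\in D_l}b_k^{-2}\le17n,\qquad0\le l\le n.$$
Let $D$ be their union and $m=\max D$. Put $d_k=2^l$ for $k\in D_l$, and $d_k=0$ for $k\notin D$. Then
\begin{equation}\label{T}
T:=\sum_{k\in D}d_kb_k^{-2}\quad\text{satisfies}\quad32\le T\le34n2^n.
\end{equation}
In both cases below we shall have $K>m$ and $s_k=\rho_k+a_kh$ for $p<k\le m$, where the $a_k$ are nonnegative integers with
\begin{equation}\label{a}
a_{k-1}-b_ka_k=d_k,\qquad k\in D.
\end{equation}
We write $A=4+\sum_{p<k\le m}a_k$.

Let us show that this already implies 1). For $k\in D$, we have $s_{k-1}-b_ks_k=d_kh$, whence
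$$b_k^{-2}\dd{\lambda d_kh}^2\le2\dd{\lambda s_{k-1}}^2+2\dd{\lambda s_k}^2.$$
The pairs $\{k-1,k\}$, $k\in D$, are disjoint, and $|\cos\pi x|\le\exp(-4\dd x^2)$. Therefore
$$\prod_k|\cos\pi\lambda s_k|\le\exp\biggl(-2\sum_{k\in D}b_k^{-2}\dd{\lambda d_kh}^2\biggr).$$
If $\dd{\lambda h}\le2^{-n}$, then 1) is trivial. Otherwise $\frac14\le2^l\dd{\lambda h}\le\frac12$ for some $0\le l\le n$.
Then $\dd{\lambda d_kh}\ge\frac14$ for $k\in D_l$, and the product is at most $\exp(-2n)<4^{-n}$.

To obtain 2) and 3), we shall rewrite the point in 2) as
\begin{equation}\label{x}
x=\sum_k\eps_ks_k+\kappa h+y=\sum_{k=p+1}^qz_k\rho_k+y,
\end{equation}
with nonnegative integers $z_k$ specified below. In both cases,
\begin{equation}\label{zK}
z_K=\kappa+\sum_{p<k\le m}a_k\eps_k\le A.
\end{equation}
Put $w_k=\rho_{k-1}^{-1}\bigl(\sum_{j=k}^qz_j\rho_j+y\bigr)\ge0$ for $p<k\le q+1$. Then
\begin{equation}\label{w}
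w_k\equiv\frac x{\rho_{k-1}}\pmod1,\qquad w_{q+1}\le\frac12,\qquad b_kw_k=z_k+w_{k+1}\quad(k\le q).
\end{equation}

\medskip
\emph{Case 1: the sequence $(b_k)$ is unbounded.} Put $a_k=0$ for $k\ge m$, and $a_{k-1}=b_ka_k+d_k$ for $p+1<k\le m$.
Then \eqref{a} holds. Choose $K>m$ with $b_K\ge2A+1$, and so large that $h=\rho_K$ satisfies $h\le\gamma$ and
$a_kh\le\eta_k$ for $p<k\le m$. Let $q=K$ and $s_k=\rho_k+a_kh$ for $p<k<K$.

Now \eqref{x} holds with $z_k=\eps_k$ for $k<K$. By \eqref{zK} and \eqref{w}, we have $w_K\le\frac12$, and downward induction gives
$$w_k\le\frac3{2b_k}<\frac12,\qquad p<k<K.$$
Substituting $z_k=b_kw_k-w_{k+1}$ into \eqref{zK} and summing by parts, we get
$$\kappa=b_Kw_K-w_{K+1}-a_{p+1}b_{p+1}w_{p+1}+\sum_{k\in D}d_kw_k.$$
Thus $e(\kappa/T)$ is a product of factors of the form $e(vw_k)$. By \eqref{w}, such a factor equals $P_{v,\xi}(x/\rho_{k-1})$,
provided $w_k\le\xi$. Take $\xi=\frac12$ for the first three factors, and $\xi=3/(2b_k)$ for $k\in D$. We obtain a
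$\rho_p$-periodic $U\in W$ with $U(x)=e(\kappa/T)$ at all the points \eqref{x}. By Theorem \ref{per} and the definition of $T$,
$$\|U\|\le(1+C_0)^3\prod_{k\in D}\Bigl(1+\frac{9C_0d_k}{4b_k^2T}\Bigr)\le(1+C_0)^3\exp(9C_0/4).$$

For $0<\theta\le\frac1{32}$, let $Q_\theta$ be the polynomial of degree at most $4$ with $Q_\theta(e(j\theta))=j\theta$,
$0\le j\le4$. It interpolates $(2\pi i)^{-1}\log\zeta$ and depends continuously on $\theta$. As $\theta\to0$, it tends to the
Taylor polynomial of that function at $\zeta=1$. Hence its coefficients are bounded by an absolute constant.
The function $u=T\,Q_{1/T}(U)$ satisfies 2), and $\|u\|\le CT$. By \eqref{T}, this gives 3).

\medskip
\emph{Case 2: $b_k\le B$ for all $k$.} Now $z_K$ does not fit into one digit and overflows into the digits preceding it.
We keep a copy of each of those digits at a distant position.

Put $a_{k-1}=d_k$ for $k\in D$, and let all other $a_k$ be zero. Since $D$ contains no two consecutive integers,
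\eqref{a} holds. Also $A\le4+B^2T$. Choose $L>m$ so large that $\rho_L\le\gamma$ and $a_k\rho_L\le\eta_k$ for $p<k\le m$.
Let $K\ge L$ be the least integer for which
$$M:=\rho_{L-1}/\rho_K\ge4A;$$
then $M\le4AB$. To the indices $j$ with $L\le j<K$, assign distinct even integers $j^*>K$ such that $2\rho_{j^*}\le\eta_j$.
Let $q$ be the largest of $K$ and the $j^*$. With $h=\rho_K$, put
$$s_k=\rho_k+a_kh\quad(p<k\le m),\qquad s_j=\rho_j+2\rho_{j^*}\quad(L\le j<K),$$
and $s_k=\rho_k$ for the remaining $k\ne K$. Then \eqref{x} holds with $z_K$ as in \eqref{zK}, with
$z_{j^*}=\eps_{j^*}+2\eps_j$, and with $z_k=\eps_k$ otherwise.

If $z_k\le1$ and $w_{k+1}\le1$, then $w_k\le\frac12$. If $z_k\le3$ and $w_{k+1}\le\frac12$, then $w_k\le\frac78$.
No two of the $j^*$ are consecutive, so downward induction gives $w_k\le\frac78$ for $k>K$. Next,
\begin{equation}\label{wL}
Mw_L=\sum_{L\le j<K}\eps_j\frac{\rho_j}h+z_K+w_{K+1},\qquad\sum_{L\le j<K}\frac{\rho_j}h\le\frac M3.
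\end{equation}
Hence $w_L\le\frac13+(A+1)/M<\frac78$, and then $w_k\le\frac12$ for $p<k<L$.

Call a quantity depending on $(\eps_k),\kappa,y$ \emph{representable with norm $c$} if it equals $g(x)$ at all the points
\eqref{x}, for some $\rho_p$-periodic $g\in W$ with $\|g\|\le c$. Let $\psi\in W$ be the continuous $1$-periodic function
with $\psi(w)=w$ on $[0,\frac78]$ that is linear on $[\frac78,1]$. For $k\le L$ and for $k>K$, we have
$w_k=\psi(x/\rho_{k-1})$, so these $w_k$ are representable with norm $C$. By \eqref{w}, the $z_k$ with $k<L$ or $k>K$
are representable with norm $CB$. This covers $\eps_k=z_k$ for $p<k\le m$. For $L\le j<K$, the digit
$\eps_j=\lfloor z_{j^*}/2\rfloor$ is a fixed cubic polynomial in $z_{j^*}\in\{0,1,2,3\}$, so it is representable with
norm $CB^3$. Finally, by \eqref{zK} and \eqref{wL},
$$\kappa=Mw_L-w_{K+1}-\sum_{L\le j<K}\eps_j\frac{\rho_j}h-\sum_{p<k\le m}a_k\eps_k.$$
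Thus $\kappa$ is representable with norm $CB^3(M+A)\le CB^6T$. In view of \eqref{T}, this proves 2) and 3).
\end{proof}

\section{Sufficient conditions}\label{suf}

The two results of this section are known. We prove them to make the Criterion self-contained, and to show that they come from
the same interpolation. We shall use a consequence of the Carlson--Beurling inequality $\|g\|^2\le C\|g\|_{L_2}\|g'\|_{L_2}$:
if functions with a common compact support and a common Lipschitz constant converge uniformly, then they converge in $W_0$.

\begin{proposition}\label{herz}
Every set $E(\rho)$, with $\rho$ as in \eqref{rho}, is a set of synthesis.
\end{proposition}

\begin{proof}
Given $f\in W_0$ and $n\ge1$, put
$$\phi(y)=f\Bigl(\frac{\rho_ny}2\Bigr)\cos^2\frac{\pi y}2+f\Bigl(\frac{\rho_n(y-1)}2\Bigr)\sin^2\frac{\pi y}2,
\qquad Z_nf(x)=\ell_\phi\Bigl(\frac{2x}{\rho_n}+\frac16\Bigr).$$
By \eqref{zig}, $\|Z_nf\|\le2\|f\|$. The function $Z_nf$ equals $f(j\rho_n)$ on $j\rho_n+[-\frac1{12}\rho_n,\frac5{12}\rho_n]$,
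$j\in\Z$, and is linear between these intervals. Hence $Z_nf\to f$ in $W_0$ for smooth compactly supported $f$, and so for all
$f\in W_0$. If $f\in I(E(\rho))$, then $Z_nf$ vanishes near $E(\rho)$, because $\sum_{j>n}\rho_j\le\rho_n/3$.
\end{proof}

This argument is due to Herz \cite{He}. The next statement is Schneider's theorem \cite{Sc}.

\begin{proposition}\label{schn}
A symmetric set $E=E(t)$ satisfying \eqref{thin} is a set of synthesis.
\end{proposition}

\begin{proof}
For any $k_0$, the set $E$ consists of finitely many disjoint translates of the symmetric set generated by $(t_k)_{k>k_0}$.
Using a partition of unity, we may therefore assume that $t_{k+1}\le t_k/8$ for all $k$.

Fix $n$ and $\lambda$. For $0\le y\le3t_{n+1}$ and $1\le k\le n+1$, put $y_k=\sum_{j=k}^n\eps_jt_j+y\in[0,3t_k]$.
For $k\le n$ and any real $\tau$,
$$e(\lambda\eps_kt_k)\,e(\tau y_{k+1})=e(\lambda y_k)\,P_{v,\xi}(y_k/t_k),\qquad v=(\tau-\lambda)t_k,\quad\xi=3t_{k+1}/t_k.$$
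The right-hand side is an absolutely convergent combination of exponentials $e(\tau'y_k)$. Start with $k=n$ and $\tau=0$, and
apply the identity to each resulting exponential for $k=n-1,\dots,1$. We obtain $G\in W$ with
$$G\Bigl(\sum_{j\le n}\eps_jt_j+y\Bigr)=e\Bigl(\lambda\sum_{j\le n}\eps_jt_j\Bigr),\qquad
\|G\|\le\prod_{k=1}^\infty\Bigl(1+9C_0\frac{t_{k+1}^2}{t_k^2}\Bigr)<\infty.$$

Let $S$ be a bounded functional on $W_0$ that annihilates $J(E)$. The set $E$ splits into the disjoint pieces
$E\cap[x,x+\frac87t_{n+1}]$, where $x=\sum_{j\le n}\eps_jt_j$. Choose $\chi_x\in W_0$ equal to $1$ near the piece of $x$ and to $0$
near the other pieces, and put $S_n=\sum_xS(\chi_x)\delta_x$. If $g\in W_0$ is constant near each piece, then $\int g\,dS_n=S(g)$.
Apply this to $g=\chi\,G(\cdot+t_{n+1})$, where $\chi\in W_0$ is a fixed function equal to $1$ near $E$.
Then $\int g\,dS_n=\widehat{S_n}(\lambda)$, and we conclude that $\sup_n\|S_n\|_*<\infty$.

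The functions that are locally constant near $E$ are dense in $W_0$. Indeed, $E$ has measure zero, and a smooth compactly
supported $g$ is approximated by $g(\int_0^x1_{\R\setminus V})$, where $V\supset E$ is open and of small measure. It follows that
$\int g\,dS_n\to S(g)$ for all $g\in W_0$. Since $S_n$ is a measure on $E$, the functional $S$ annihilates $I(E)$.
By the Hahn--Banach theorem, $I(E)=J(E)$.
\end{proof}

\section{Necessary conditions}\label{nec}

Proposition \ref{schn} is one half of the Criterion. The other half is contained in the following statement.

\begin{theorem}\label{sharp}
Let $\xi_k>0$ and $\sum\xi_k^2=\infty$. There is a symmetric set with $t_{k+1}/t_k\le\xi_k$ for all $k$ that is not a set of weak
synthesis. If $\xi_k\to0$, one can also have $t_{k+1}/t_k\sim\xi_k$.
\end{theorem}

\begin{proof}
Put $b_1=4$ and $b_{k+1}=4+\lceil1/\xi_k\rceil$. Then $b_{k+1}^{-1}\ge\frac16\min(\xi_k,1)$, so $\sum b_k^{-2}=\infty$.
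Theorem \ref{main} with $\eta_k=\rho_k/b_k$ gives a set for which
$$\frac1{b_{k+1}(1+1/b_k)}\le\frac{t_{k+1}}{t_k}\le\frac{1+1/b_{k+1}}{b_{k+1}}\le\frac1{b_{k+1}-1}\le\xi_k.$$
Both assertions follow.
\end{proof}

By Proposition \ref{herz}, all the sets $E(\rho)$ are sets of synthesis. We can now tell for which of them this property is stable.

\begin{theorem}\label{stable}
Let $\rho$ be given by \eqref{rho}. There exist $\eta_k>0$ such that every symmetric set with $|t_k-\rho_k|\le\eta_k$, $k\ge1$,
is a set of synthesis if and only if $\sum b_k^{-2}<\infty$.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{main}. For sufficiency, take $\eta_k=\rho_k/10$. Then $t_{k+1}/t_k\le2/b_{k+1}$, and
Proposition \ref{schn} applies.
\end{proof}

\section{Concluding remarks}

The series in \eqref{deff} defines a $1$-periodic function, and the measures $T_N$ are uniformly bounded as functionals on all of $W$.
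Hence the proof of Theorem \ref{main} applies equally to the algebra of absolutely convergent Fourier series on $\R/\Z$.
By \eqref{tail}, $E\subset\rho_q\Z+[0,\rho_q/2]$ for infinitely many $q$. So $E$ is an $H$-set of Rajchman, and therefore a set of
uniqueness (see \cite[Vol.~I, Ch.~IX]{Zg}). In particular, the failure of synthesis does not come from a measure whose
transform vanishes at infinity.

The obstruction can be written down. Since $h_{1,N}\le4^{-N}$, it follows from \eqref{cauchy} that the transforms of $S_{1,N}$
converge uniformly to
$$\widehat{\mu_1}(\lambda)\sum_{n=1}^\infty(-3)^n\bigl(e(\lambda t_{K(1,n)})-1\bigr).$$
This bounded function has its spectrum in $E$, but it is not a weak$^*$ limit of trigonometric polynomials with frequencies in $E$.

Two questions are not settled here. The assumption $b_k\ge4$ leaves room for the copied digits in Case 2 of Lemma \ref{block},
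and we do not know whether Theorem \ref{main} holds for $\rho_k=3^{-k}$. Also, although the ratios $t_{k+1}/t_k$ in our examples may
converge as fast as desired, they are not constant. Our results do not decide the case $t_k=\theta^{-k}$ with $\theta$ not a Pisot number.

\end{document}
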